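\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Or}{\operatorname{Or}}
\newcommand{\Nand}{\operatorname{Nand}}

\newtheorem*{theorem*}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{proposition}[prop]{Proposition}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{theorem}[prop]{Theorem}

\begin{document}

\title{Universality of the horofunction boundary of braid groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the braid group $B_n$ with the word metric of the Artin
generators. For $n\ge 4k+28$, we determine the restrictions of its
horofunctions to the free abelian subgroup generated by
$\sigma_1,\sigma_3,\dots,\sigma_{2k-1}$: every normalised function that
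changes by $\pm1$ along each edge occurs. We also show that, for each fixed
$n\ge47$, it is undecidable whether a regular language of braid words
contains a geodesic. Both results come from a method of making the word
metric carry out computations. Its simplest instance disproves Stallings'
conjecture on minimal braid words for all $n\ge7$.
\end{abstract}

\maketitle

\section{Introduction}

Let $d$ be the word metric of a finitely generated group. Following
Gromov~\cite{gromov}, represent each element $z$ by the function
\[
\psi_z(x):=d(x,z)-d(1,z).
\]
The pointwise limits of these functions that are not themselves of this form
are the horofunctions, and they make up a compact space, the horofunction
boundary. Those that are limits along geodesic rays are called Busemann
points. Rieffel~\cite{rieffel} used this boundary to study metrics on the
state spaces of group C*-algebras, which raised the problem of describing it
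for particular groups.

For the braid groups $B_n$ with their Artin generators
$\sigma_1,\dots,\sigma_{n-1}$, Webster and Winchester~\cite{ww} found
horofunctions that are not Busemann points. Walsh~\cite{walsh} then described
the entire boundary of $B_3$, and of every Artin group of dihedral type. His
description rests on a closed formula for the word length, derived from work
on geodesics by Berger~\cite{berger}, Sabalka~\cite{sabalka}, and Mairesse and
Math\'eus~\cite{mm}. One would like to know whether there is a similar theory
for all braid groups. There are grounds for hope: the geodesics form a regular
language in Artin groups of large type~\cite{holtrees}, and also in $B_n$ if
the Garside generators are used instead~\cite{charneymeier}. For partial
results and experiments with the Artin generators, see~\cite{am,fromentin}.

We show that the situation on many strands is entirely different. Call
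$f:\Z^k\to\Z$ a \emph{height function} if $|f(m)-f(m')|=1$ whenever $m$ and
$m'$ are neighbours. The Cayley graph of $B_n$ is bipartite, so every
horofunction restricts to a height function on
$\langle\sigma_1,\sigma_3,\dots,\sigma_{2k-1}\rangle\cong\Z^k$. In $B_3$ the
restrictions to $\langle\sigma_1\rangle$ are convex, and so there are only
countably many. Our main result is that, with enough strands, there is no
constraint whatever.

\begin{theorem*}
Let $k\ge1$ and $n\ge4k+28$. For every height function $f$ on $\Z^k$ with
$f(0)=0$, there is a horofunction $\xi$ of $B_n$ such that
\[
\xi(\sigma_1^{m_1}\sigma_3^{m_2}\cdots\sigma_{2k-1}^{m_k})=f(m)
\qquad\text{for all $m\in\Z^k$.}
\]
If equality is required only on a finite set, then $\xi$ may be taken to be a
Busemann point.
\end{theorem*}

The number of strands does not depend on $f$. Thus the boundary of a single
braid group maps continuously and equivariantly onto the space of all height
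functions modulo constants. In particular, the action of $\sigma_1$ on the
boundary of $B_{28}$ has the full shift on two symbols as a factor.

The geodesics are correspondingly complicated.

\begin{theorem*}
Fix $n\ge47$. No algorithm decides, given a finite automaton over the Artin
generators of $B_n$ and their inverses, whether it accepts a geodesic word.
In particular, the language of geodesics of $B_n$ is not regular, not
context-free, and not indexed.
\end{theorem*}

The convexity just mentioned is equivalent to the statement that, if $w$ is a
word and $s$ a letter such that $ws$ is geodesic, then $wss$ is geodesic. In
$B_3$ this follows from the criterion for geodesics in~\cite{sabalka,mm}.
Stallings conjectured it for all braid groups~\cite[Problem~1.8]{kirby}, and
Alekseev and Mamedov~\cite{am} verified it for homogeneous words. The first
theorem shows that it fails in the strongest possible way. A single failure
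needs far fewer strands.

\begin{theorem*}
For each $n\ge7$, there is a word $w$ in $B_n$ such that $w\sigma_5$ is
geodesic and $w\sigma_5\sigma_5$ is not.
\end{theorem*}

Standard parabolic subgroups of Artin groups are convex~\cite{charneyparis},
so the last two theorems pass to all Artin groups having the relevant braid
group as such a subgroup. We do not know whether Stallings' conjecture holds
on four, five or six strands.

The proofs have three parts. In Section~\ref{sec:tours}, we show that one
extra strand can force the others to visit any given sequence of cosets of a
certain kind. In Section~\ref{sec:six}, we find a braid on six strands whose
length detects a disjunction. In Section~\ref{sec:programs}, we combine these
to run programs whose variables are linking numbers. The first two theorems
are deduced in Section~\ref{sec:main}.

The closest earlier work is Paterson and Razborov's proof~\cite{pr} that
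recognising geodesics is co-NP-complete when the number of strands is part of
the input. The idea of controlling ``wires'' by a ``weft'', and of arranging
strands in layers, is theirs; layers are also used in~\cite{vernitski}. Lower
bounds obtained by deleting strands appear in~\cite{am}. We build height
functions in the way that work functions are built in the theory of metrical
task systems~\cite{bls}.

\section{Tours}
\label{sec:tours}

In $\sigma_i$, the strand in position $i$ passes over its right neighbour. We
write $|\beta|$ for the word length of a braid and $\exp(\beta)$ for its
exponent sum. The \emph{linking number} of two strands is their signed number
of crossings. In any word, the number of crossings of two strands is at least
the absolute value of their linking number and has the same parity. Deleting
strands shows that $B_m\subset B_n$ is isometrically embedded.

Fix $N$ and let $\Delta=\Delta_N$ be the half twist in $B_N$. Conjugation by
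$\Delta$ exchanges $\sigma_i$ and $\sigma_{N-i}$. So right multiplication by
$\Delta$ is an automorphism of the Cayley graph. It changes neither the pair of
strands that cross along an edge nor the sign of the crossing.

Let $\cP$ be a partition of $\{1,\dots,N\}$ into intervals, called blocks, and
let $B_\cP$ be generated by those $\sigma_i$ for which $i$ and $i+1$ lie in the
same block. A \emph{station} is a set of the form
\[
gB_\cP\langle\Delta\rangle=\{gb\Delta^t\mid b\in B_\cP,\ t\in\Z\}.
\]
Fix stations $S_j=g_jB_{\cP_j}\langle\Delta\rangle$, for $1\le j\le s$. A
\emph{tour} to $g\in B_N$ is a path from $1$ to $g$ in the Cayley graph
together with vertices $h_j=g_jb_j\Delta^{t_j}\in S_j$, its \emph{stops}, which
the path visits in this order. Consecutive stops may coincide. The stops cut
the path into \emph{legs}. Let $L(g)$ be the least length of a tour to $g$.
Our aim is to express $L$ in terms of the word length of $B_{N+1}$.

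In $B_{N+1}$, call the last strand the \emph{weft} and the others
\emph{wires}. Let $F$ be the group of pure braids that become trivial when the
weft is deleted. It is free on
\[
x_i:=\sigma_N\cdots\sigma_{i+1}\,\sigma_i^2\,\sigma_{i+1}^{-1}\cdots\sigma_N^{-1},
\qquad 1\le i\le N,
\]
and conjugation by $B_N$ is the usual action on the fundamental group of the
punctured disc. Let $\Gamma$ be the graph with vertices $1,\dots,N+1$ and, for
each $i$, two directed edges $i\to i+1$ and $i+1\to i$, both labelled
$\sigma_i$. Words in which every crossing involves the weft are paths in
$\Gamma$, a negative letter being an edge traversed backwards. This identifies
$F$ with $\pi_1(\Gamma,N+1)$. We call an element of $F$ \emph{cyclically
positive} if its cyclically reduced closed path traverses no edge backwards.

For an interval $I=\{i,\dots,j\}$, put $x_I:=x_i\cdots x_j$. This represents
the round curve about the punctures in $I$, and it commutes with $B_\cP$ when
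$I$ is a union of blocks. The element
$\partial:=x_1\cdots x_N=\sigma_N\cdots\sigma_1\sigma_1\cdots\sigma_N$ commutes
with all of $B_N$. For $K\ge0$, we have the positive word
\begin{equation}\label{eq:positive}
x_I^K\partial=\sigma_N\cdots\sigma_{j+1}
(\sigma_j\cdots\sigma_i\sigma_i\cdots\sigma_j)^K
\sigma_j\cdots\sigma_1\sigma_1\cdots\sigma_N.
\end{equation}
Let $\cI(\cP)$ consist of the blocks of $\cP$ and the unions of two adjacent
blocks.

\begin{lemma}\label{lem:round}
Let $h\in B_N$. If $h^{-1}x_Ih$ is cyclically positive for all
$I\in\cI(\cP)$, then $h\in B_\cP\langle\Delta\rangle$.
\end{lemma}
\begin{proof}
In the abelianisation of $F$, the element $h^{-1}x_Ih$ is a sum of distinct
basis elements. For a positive closed path, the coefficient of $x_i$ is the
number of times it traverses each of the two edges labelled $\sigma_i$. So the
closed path of $h^{-1}x_Ih$ runs once back and forth over an interval. In other
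words, $h$ carries the round curve about $I$ to a round curve.

The permutation of $h$ therefore sends blocks to intervals and adjacent blocks
to adjacent intervals, and so it preserves or reverses their order. Replacing
$h$ by $h\Delta$ if necessary, we may assume that it preserves the order. Then
$h$ fixes the round curve about each $I\in\cI(\cP)$. Since it fixes those about
the blocks, it is the product of an element of $B_\cP$ and a cabling of a pure
braid $\hat h$ having one strand for each block. The braid $\hat h$ fixes the
round curve about each two consecutive punctures, and so commutes with the half
twist exchanging them. Hence $\hat h$ is central, and is a power of the full
twist; see~\cite[Chapters~3 and~9]{fm} for these standard facts. Its cabling
lies in $B_\cP\langle\Delta^2\rangle$.
\end{proof}

\begin{lemma}\label{lem:cover}
Let $C\in\N$ and $a_0,\dots,a_r,\gamma_1,\dots,\gamma_r\in F$, with
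$\exp(\gamma_j)>0$ for all $j$. For all large $K$, the following holds.
Suppose that
\begin{equation}\label{eq:cover}
a_0\gamma_1^Ka_1\cdots\gamma_r^Ka_r=\prod_{i=0}^{c}h_iw_ih_i^{-1},
\end{equation}
where $c\le C$, each $h_i\in B_N$ has length at most $C$, and each $w_i$ is a
loop in $\Gamma$ with at most $C+N$ backward steps. Then there are indices
$i_1\le\dots\le i_r$ such that each $h_{i_j}^{-1}\gamma_jh_{i_j}$ is cyclically
positive.
\end{lemma}
\begin{proof}
We work in the tree covering $\Gamma$. The cancellation between $\gamma_j^K$
and $a_j\gamma_{j+1}^K$ is bounded independently of $K$. Otherwise a positive
power of $\gamma_j$ would be conjugate to a negative power of $\gamma_{j+1}$,
which the exponent sums forbid. So the geodesic $A$ from $1$ to the
element~\eqref{eq:cover} contains disjoint segments $A_1,\dots,A_r$, in this
order, such that $A_j$ runs $K-O(1)$ times around the closed path of
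$\gamma_j$.

Let $P_i$ be the product of the first $i$ factors on the right
of~\eqref{eq:cover}, and let $Q_i$ be the furthest along $A$ of the projections
of $P_0,\dots,P_i$ to $A$. The segments $[Q_i,Q_{i+1}]$ subdivide $A$ in order.
Each non-trivial one lies in $[P_i,P_{i+1}]$, with the same orientation. Choose
$i_j$ so that $[Q_{i_j},Q_{i_j+1}]$ contains at least a fraction $1/(C+1)$ of
$A_j$. These indices are non-decreasing.

For $i=i_j$, the reduced path of $h_iw_ih_i^{-1}$ runs at least $K/(C+1)-O(1)$
consecutive times around the closed path of $\gamma_j$. There are finitely many
possibilities for $h_i$, and an automorphism of a free group causes only
bounded cancellation between the images of two halves of a reduced
word~\cite{cooper}. So the reduced path of $w_i$ runs at least $K/(C+1)-O(1)$
times around the closed path of $h_i^{-1}\gamma_jh_i$. Once this number exceeds
$C+N$, that closed path can have no backward step.
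\end{proof}

Fix $M\ge1$. Call $\Phi\in F$ \emph{admissible} if
\[
\Phi=\prod_{j=1}^s g_j\,\partial^MJ_j\,\partial^Mg_j^{-1},
\]
where each $J_j$ is a product of words~\eqref{eq:positive} with
$I\in\cI(\cP_j)$ and arbitrary exponents $K\ge0$.

\begin{proposition}\label{prop:tour}
\begin{enumerate}
\item[(i)] Suppose a tour to $g$ has length $\ell$ and satisfies
$|t_{j+1}-t_j|\le2M$ for $0\le j\le s$, where $t_0=t_{s+1}=0$. Then, for every
admissible $\Phi$, the braid $\Phi g$ is represented by a word of length
$\exp(\Phi)+\ell$.
\item[(ii)] For every finite $G\subset B_N$, there is an admissible $\Phi$ such
that $|\Phi g|\ge\exp(\Phi)+L(g)$ for all $g\in G$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) Put $h_0:=1$. Since $b_j$ commutes with $J_j$,
\[
\Phi g=\Big(\prod_{j=1}^s(h_{j-1}^{-1}h_j)\,
\partial^M\Delta^{-t_j}J_j\Delta^{t_j}\partial^M\Big)h_s^{-1}g.
\]
We have $\Delta_{N+1}=\Delta\sigma_N\cdots\sigma_1$, and
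$\Delta_{N+1}^2=\Delta^2\partial$ is central. Hence
\[
\Delta^{-t}J\Delta^t=\partial^{\lfloor t/2\rfloor}J'\partial^{-\lceil t/2\rceil},
\]
where $J'=J$ for even $t$ and
$J'=\sigma_N\cdots\sigma_1\bar J\sigma_1\cdots\sigma_N$ for odd $t$. Here
$\bar J$ is $J$ with each $\sigma_i$ replaced by $\sigma_{N+1-i}$. As
$\partial$ commutes with $B_N$, we may collect its powers along each leg. The
hypothesis makes all the resulting exponents non-negative. We obtain a word
consisting of the legs of the tour, separated by positive words of total length
$\exp(\Phi)$.

(ii) Let $C:=\max_GL$ and take
$J_j:=\big(\prod_{I\in\cI(\cP_j)}x_I^K\partial\big)^{C+1}$. Then $\Phi$ has the
form of the left side of~\eqref{eq:cover}, the $\gamma$'s being the elements
$g_jx_Ig_j^{-1}$. Choose $K$ as in Lemma~\ref{lem:cover}.

Suppose that a word for $\Phi g$ has length less than $\exp(\Phi)+L(g)$. Write
it as $W_0\tau_1W_1\cdots\tau_cW_c$, where the $\tau_i$ are the crossings of
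two wires. Deleting the weft leaves a word $\tau_1'\cdots\tau_c'$ for $g$. The
$W_i$ therefore have total exponent sum $\exp(\Phi)$. If they contain $\nu$
negative letters, then
\begin{equation}\label{eq:short}
c+2\nu<L(g)\le C.
\end{equation}
Put $\kappa_p:=\sigma_N\cdots\sigma_p$, with $\kappa_{N+1}:=1$. If the weft is
in position $p$ during $\tau_i$, then $\tau_i=\kappa_p^{-1}\tau_i'\kappa_p$.
Substituting this gives $\Phi=\prod_ih_iw_ih_i^{-1}$, where now
$h_i:=\tau_1'\cdots\tau_i'$, and $w_i=\kappa_pW_i\kappa_{p'}^{-1}$ is a loop
with at most $\nu+N$ backward steps.

Lemma~\ref{lem:cover} assigns to the occurrences of the $x_I^K$ in $\Phi$ a
non-decreasing sequence of indices in $\{0,\dots,c\}$. For each $j$, the index
is constant on at least one of the $C+1$ repetitions in $J_j$, say equal to
$i(j)$. By Lemma~\ref{lem:round}, $h_{i(j)}\in S_j$. So
$\tau_1'\cdots\tau_c'$ is a tour to $g$, contradicting~\eqref{eq:short}.
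\end{proof}

\section{A braid on six strands}
\label{sec:six}

Suppose that the strands of a diagram are divided into two layers, and that the
upper layer passes over the lower whenever they meet. The braid is then
determined by the braids of the two layers and by the initial and final orders
of the strands. Let $H\in B_6$ have upper layer $a_1,a_2,a_3$ with braid
$\sigma_1\sigma_2^{-1}\sigma_1$, lower layer $b_1,b_2,b_3$ with braid
$\sigma_2^{-1}\sigma_1\sigma_2^{-1}$, and initial and final orders
\[
a_1\,b_1\,b_2\,a_2\,a_3\,b_3\qquad\text{and}\qquad a_3\,b_3\,b_2\,a_2\,a_1\,b_1.
\]
The three pairs $a_ib_i$ have linking number $0$. The six pairs $a_1a_2$,
$a_2a_3$, $b_1b_3$ and $a_ib_j$ with $i<j$ have linking number $1$, and the
remaining six have linking number $-1$. We call the thirteen pairs other than
$a_1b_1$ and $a_3b_3$ \emph{plain}, and use the same word for their crossings.
Put
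\[
H(x,y;x',y'):=\sigma_1^{-x}\sigma_5^{-y}H\sigma_5^{x'}\sigma_1^{y'},
\qquad H_{x,y}:=H(x,y;x,y).
\]

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(i)] $H_{1,0}$, $H_{0,1}$ and $H_{1,1}$ have length $12$.
\item[(ii)] $H=H_{0,0}$ has length greater than $12$.
\item[(iii)] Suppose that a word for $H(x,y;x',y')$ has just twelve plain
crossings, and that each of $a_1b_1$ and $a_3b_3$ crosses with only one sign.
Then the closed interval between $x$ and $x'$ meets $\{0,1\}$, and so does that
between $y$ and $y'$.
\item[(iv)] Every word for $H(x,y;x',y')\Delta^\tau$ has at least $12+3|\tau|$
plain crossings.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For $x,y\in\{0,1\}$, the braid $H_{x,y}$ has the same layers as $H$. At both
ends, the order of $a_1,b_1$ is reversed if $x=1$, and that of $a_3,b_3$ is
reversed if $y=1$. Following the strands, one checks that these words fit this
description:
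\begin{align*}
H_{1,0}&=\sigma_2\,(\sigma_3\sigma_4^{-1}\sigma_3)\,
\sigma_2^{-1}\sigma_1^{-1}\sigma_5\sigma_4\,
(\sigma_3^{-1}\sigma_2\sigma_3^{-1})\,\sigma_4^{-1},\\
H_{0,1}&=\sigma_4\,(\sigma_3^{-1}\sigma_2\sigma_3^{-1})\,
\sigma_1\sigma_2\sigma_4^{-1}\sigma_5^{-1}\,
(\sigma_3\sigma_4^{-1}\sigma_3)\,\sigma_2^{-1},\\
H_{1,1}&=\sigma_2\sigma_4\sigma_3\,(\sigma_2^{-1}\sigma_1\sigma_2^{-1})\,
(\sigma_4\sigma_5^{-1}\sigma_4)\,\sigma_3^{-1}\sigma_4^{-1}\sigma_2^{-1}.
\end{align*}
The linking numbers show that no word is shorter.

For the next two parts, we use the representation of $B_3$ given by
$\sigma_1\mapsto\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and
$\sigma_2\mapsto\left(\begin{smallmatrix}1&0\\-1&1\end{smallmatrix}\right)$,
and write $\rho(\beta)$ for the upper right entry of the matrix of $\beta$.

(ii) In a word of length $12$, the pairs $a_ib_i$ never cross and all other
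pairs cross once. So the strands $a_i$ spell $\sigma_1\sigma_2^{-1}\sigma_1$ or
$\sigma_2\sigma_1^{-1}\sigma_2$. These braids are different, since $\rho$ takes
the values $3$ and $-1$ on them, and so the first is spelt. Likewise, the $b_i$
spell $\sigma_2^{-1}\sigma_1\sigma_2^{-1}$. At some moment, therefore, $a_2$ is
to the left of both $a_1$ and $a_3$. At that moment, the positions satisfy
$b_2<a_2<a_1<b_1$ and $b_2<a_2<a_3<b_3$. But in the word
$\sigma_2^{-1}\sigma_1\sigma_2^{-1}$, the strand $b_2$ is never leftmost.

(iii) The strands $a_1,b_1,a_2$ form the braid
$\sigma_1^{-x}\sigma_2^{-1}\sigma_1\sigma_2^{x'}$. Since $a_2$ crosses each of
the other two once, with opposite signs, they spell a word
$\sigma_1^{m-x}\sigma_2^{\pm1}\sigma_1^{\mp1}\sigma_2^{x'-m}$ with $m$ between
$x$ and $x'$. Hence
\[
1-2m=\rho(\sigma_1^{-m}\sigma_2^{-1}\sigma_1\sigma_2^m)
=\rho(\sigma_2^{\pm1}\sigma_1^{\mp1})=\mp1,
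\]
and $m\in\{0,1\}$. The strands $a_1,a_3,b_3$ form
$\sigma_2^{-y}\sigma_1^{-1}\sigma_2\sigma_1^{y'}$, to which the same argument
applies with $\sigma_1$ and $\sigma_2$ exchanged.

(iv) The linking numbers give the lower bound $6|\tau+1|+6|\tau-1|+|\tau|$. This
suffices unless $\tau=\pm1$, when two more crossings are needed. If $\tau=-1$,
then $a_1$ and $a_3$ must cross. So $a_2$, which starts between them, must cross
one of them, although it has linking number $0$ with each. If $\tau=1$, the same
is true of $b_1,b_2,b_3$.
\end{proof}

\begin{theorem}\label{thm:stallings}
For each $n\ge7$, there is a word $w$ in $B_n$ such that $w\sigma_5$ is
geodesic and $w\sigma_5\sigma_5$ is not.
\end{theorem}
\begin{proof}
Take $N=6$ and $M=1$. Let $v:=\Delta\Delta_4^{-1}\sigma_5^{-1}$, a positive braid
of length $8$, and $u:=\sigma_1\Delta_4^{-1}$, a negative braid of length $5$
that commutes with $\sigma_5$. Put $g:=vHu$ and consider the stations
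\[
S_1:=v\langle\sigma_5\rangle\langle\Delta\rangle,\qquad
S_2:=vH\langle\sigma_1,\sigma_5\rangle\langle\Delta\rangle.
\]
By Lemma~\ref{lem:H}(i), there are tours
\[
1\to v\to vH\sigma_5\to g\sigma_5
\qquad\text{and}\qquad
1\to v\sigma_5\Delta^{-1}\to vH\sigma_1\Delta^{-1}\to g\sigma_5^{-1}
\]
of lengths $8+13+5=26$ and $6+12+8=26$.

We claim that $L(g)\ge26$. Consider a tour to $g$ with stops
$v\sigma_5^y\Delta^t$ and $vH\sigma_5^{x'}\sigma_1^{y'}\Delta^{t'}$, and name the
strands as in the factor $H$. By linking numbers and Lemma~\ref{lem:H}(iv), the
numbers of plain crossings on its three legs are at least
\[
8|1+t|+5|t|\ge8+3t,\qquad 12+3|t'-t|,\qquad 5|1+t'|+8|t'|\ge5-3t'.
\]
The sum is at least $25+3(t-t')+3|t'-t|\ge25$. Suppose the tour has length $25$.
Then all these inequalities are equalities, which forces $t\le t'\le0$, and the
pairs $a_1b_1$ and $a_3b_3$ never cross. The linking number of $a_1b_1$ on the
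first leg is $t$. So $t=t'=0$, and then $y=x'=y'=0$. The middle leg is now a word
of length $12$ for $H$, contrary to Lemma~\ref{lem:H}(ii).

Proposition~\ref{prop:tour} provides $\beta=\Phi g\in B_7$ with
$|\beta\sigma_5^{\pm1}|\le\exp(\Phi)+26\le|\beta|$. By parity,
$|\beta\sigma_5^{\pm1}|=|\beta|-1$. Let $w$ be a geodesic word for
$\beta\sigma_5^{-1}$.
\end{proof}

\section{Programs}
\label{sec:programs}

A program has integer \emph{variables}, whose values it can change, and integer
\emph{parameters}, whose values it cannot. A \emph{term} is a variable or
parameter plus an integer constant. A \emph{program} is a finite list of
instructions of the following kinds, in which each variable is chosen before it
is used:
\begin{itemize}
\item choose a new value for a variable;
\item assert that $A\le B$;
\item assert $\Or(A,B;C)$: the terms $A$ and $B$ lie in $\{C,C+1\}$ and are not
both equal to $C$;
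\item assert $\Nand(A,B;C)$: the terms $A$ and $B$ lie in $\{C,C+1\}$ and are
not both equal to $C+1$.
\end{itemize}
An \emph{execution} is a way of making the choices so that every assertion
holds. The next lemma is the reason that our number of strands stays bounded.

\begin{lemma}\label{lem:relation}
Let $v_0,\dots,v_k$ be variables or parameters and let $R\subset\Z^k$ be finite.
One can construct a list of instructions that chooses only five auxiliary
variables and can be executed if and only if $(v_1-v_0,\dots,v_k-v_0)\in R$. In
an execution, all the terms used are within a constant of $v_0$, and this
constant can be computed from $R$.
\end{lemma}
\begin{proof}
Take $D$ with $R\subset(-D,D)^k$ and assert that $|v_i-v_0|\le D$ for all $i$.
We encode false by the value $v_0$ and true by $v_0+1$.

First we compute the truth value $b$ of the statement $v_i-v_0>\alpha$, where
$|\alpha|\le D+1$. Let $T:=2D+3$. Choose $b$ and write $y_0:=v_0$ and $y_1:=b$.
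For $j=1,\dots,T-1$, choose $y_{j+1}$ and assert both
\[
\Or(y_{j-1}+1,y_{j+1};y_j)\qquad\text{and}\qquad\Nand(y_{j-1}+1,y_{j+1};y_j).
\]
Together, these say that $y_{j+1}-y_j=y_j-y_{j-1}\in\{0,1\}$. So $b$ is a truth
value and $y_T=v_0+T(b-v_0)$. Now assert that $y_T-T+1\le v_i-\alpha\le y_T$.
This holds exactly when $b$ is correct. Three variables, used cyclically,
suffice for $y_2,\dots,y_T$.

The negation $b'$ of a truth value $b$ is determined by $\Or(b,b';v_0)$ and
$\Nand(b,b';v_0)$. The disjunction $c'$ of $b$ and $c$ is determined by
$\Or(b,c;c'-1)$. For $b'$ and $c'$ we may reuse two of the three cyclic
variables. So, with a fifth variable $c$ to accumulate the result, we can
evaluate any disjunction of statements $v_i-v_0>\alpha$ and their negations, and
assert that it is true. One such disjunction excludes any given point. Exclude
in turn each integer point of $[-D,D]^k\setminus R$.
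\end{proof}

We now translate programs into sequences of stations. Let
\begin{equation}\label{eq:N}
N:=6+4\cdot\sharp\{\text{variables}\}+2\cdot\sharp\{\text{parameters}\},
\end{equation}
and assume $N\ge8$. The pairs of strands $(2i-1,2i)$ with $i\ne2$ are called
\emph{registers}, and all other pairs of strands are \emph{plain}. Let $W\ge25$
be the number of plain pairs. Each register $r$ has a generator $s_r$, which
exchanges its two strands, and a \emph{direction} $\epsilon_r\in\{1,0,-1\}$. The
registers $p:=(1,2)$ and $q:=(5,6)$ have directions $1$ and $-1$. Of the others,
each variable receives two, with directions $1$ and $-1$, and each parameter
receives one, with direction $0$.

A \emph{state} $\bx$ consists of an integer $t$, the \emph{frame}, and an integer
value $x_r$ for each register. In the braid
\[
c(\bx):=\Big(\prod_rs_r^{x_r-t}\Big)\Delta^t,
\]
the register $r$ has linking number $x_r$ and every plain pair has linking
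number $t$.

A \emph{step} consists of a braid $g$ and a condition on states. Given a sequence
of steps, let $g_j$ be the product of the first $j$ braids, and let $S_j$ be the
set of $g_jc(\bx)$ such that $\bx$ satisfies the $j$th condition. We use the
following steps. Only the first kind imposes a condition.
\begin{itemize}
\item A \emph{test} has $g=1$ and requires $x_r=t+\alpha_r$ for all $r$ in a
given set of registers, possibly empty, the $\alpha_r$ being given integers.
\item A \emph{release of $r$}, where $\epsilon_r\ne0$, has
$g=s_r^{2M\epsilon_r}$.
\item A \emph{release of the frame} has
$g=\Delta_6^{-4M}\Delta^{2M}\prod_rs_r^{\pm2M}$, the signs being chosen so that
every register has linking number $0$. The thirteen plain pairs among the first
six strands have linking number $-2M$, and the other plain pairs have $2M$.
\item A \emph{gate} is a sequence of four steps with braids
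$H,H^{-1},H,H^{-1}$. After the first and the third, $p$ and $q$ have changed
places, and there we exchange $s_p$ and $s_q$ in the definition of $c(\bx)$. A
\emph{mirror gate} is the same, with every crossing of $H$ reversed.
\end{itemize}
Each $S_j$ is a station, whose blocks of size two are the registers not being
tested. Every stop of a tour has a state, and the tour starts in the zero state.
We consider only tours whose end point is $g_sc(\bx)$, where $\bx$ vanishes
except at the parameters. We regard the final leg as belonging to one more empty
test.

Consider a leg from state $\bx$ to state $\bx'$, belonging to a step with braid
$g$, and put $\tau:=t'-t$. On this leg, the linking number of a plain pair is its
linking number in $g$ plus $\tau$. The linking number $l_r$ of a register is its
linking number in $g$ plus $x_r'-x_r$. Let $n_0$ be the number of plain crossings
on the leg, and $n_r$ the number of crossings of the register $r$. Let
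$\mu(g)$ be the sum of the absolute values of the plain linking numbers of $g$.
Define the \emph{excess} of the leg to be
\begin{equation}\label{eq:excess}
\big(n_0-\mu(g)-(W-26)\tau\big)+\sum_r\big(n_r-\epsilon_rl_r\big).
\end{equation}
The terms involving the states telescope. Therefore
\begin{equation}\label{eq:length}
\text{length of a tour}=c_0+\text{total excess of its legs},
\end{equation}
where $c_0$ depends only on the sequence of steps. We call a leg \emph{perfect}
if its excess is zero.

\begin{lemma}\label{lem:excess}
\begin{enumerate}
\item[(i)] The excess of a leg is the sum of $|x_r'-x_r|$ over the parameters,
plus a non-negative even integer.
\item[(ii)] On a perfect leg, the parameters are unchanged, the frame is
unchanged unless it is released, and $\epsilon_r(x_r'-x_r)\ge0$ unless $r$ is
released.
\item[(iii)] For a test or a release, a perfect leg exists whenever the states
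are as in \textup{(ii)} and the released quantity, if any, changes by at most
$2M$.
\item[(iv)] If the four legs of a gate are perfect and lead from $\bx$ to $\bx'$,
then $\max(x_p',x_q)\ge t+1$. Four perfect legs with constant state exist if
$x_p,x_q\in\{t,t+1\}$ are not both $t$.
\item[(v)] If the four legs of a mirror gate are perfect, then
$\min(x_p,x_q')\le t-1$. Four perfect legs with constant state exist if
$x_p,x_q\in\{t-1,t\}$ are not both $t$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first bracket in~\eqref{eq:excess} is even, because
$n_0\equiv\mu(g)+W\tau$ modulo $2$. For a release of the frame, add up the plain
linking numbers of the leg, taking the thirteen exceptional ones with a minus
sign. This gives $n_0\ge\mu(g)+(W-26)\tau$. For every other step, the linking
numbers give $n_0\ge\mu(g)+(W-12)|\tau|$, and $W-12>|W-26|$. So the bracket is
non-negative, and outside releases of the frame it can vanish only if $\tau=0$.
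If $\epsilon_r\ne0$, then $n_r-\epsilon_rl_r$ is twice the number of crossings of
$r$ having sign $-\epsilon_r$. If $\epsilon_r=0$, then $l_r=x_r'-x_r$. This proves
(i) and (ii).

(iii) Under the hypotheses, a leg is perfect provided each pair of strands
crosses with only one sign. After right multiplication by $\Delta^{-t}$, the leg
has to spell a product of powers of the $s_r$ followed by $\Delta_6^i\Delta^j$,
for some $i$ and $j$. Now $\Delta^j$ is the product of $\Delta_6^j$, of the $s_r^j$
with $r\ne p,q$, and of a cabled $j$th power of a half twist, with cables of
widths $6,2,\dots,2$. Similarly, $\Delta_6^{i+j}$ is $(s_ps_q)^{i+j}$ times
$\Delta_4^{i+j}$ cabled with widths $2,1,1,2$. Collecting the powers of each $s_r$
on the left gives a word of the required kind.

(iv) The frame is constant. Multiply on the right by $\Delta^{-t}$ and keep only
the first six strands. Each leg has twelve plain crossings, $p$ crosses only
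positively, and $q$ only negatively. Let $u_0\le\dots\le u_4$ and
$v_0\ge\dots\ge v_4$ be the successive values of $x_p-t$ and $x_q-t$, and suppose
that $u_4\le0$ and $v_0\le0$. Lemma~\ref{lem:H}(iii), applied to the first and
third legs, gives $u_1=0$ and $v_2=0$. So $u_1=u_2=v_1=v_2=0$, and the second leg
is a word of length $12$ for $H^{-1}$. This contradicts Lemma~\ref{lem:H}(ii).
The existence statement is Lemma~\ref{lem:H}(i).

(v) Reversing all crossings negates $x_p-t$ and $x_q-t$. The argument for (iv)
then applies with the roles of $p$ and $q$ exchanged.
\end{proof}

To \emph{load} a term $v+\alpha$ means to release the frame and then test that
$x_r=t-\alpha$ for each register $r$ of $v$. We translate the instructions into
steps as follows.
\begin{itemize}
\item Choose $v$: release both registers of $v$; load $v$.
\item Assert $A\le B$: release $p$; load $A$; test $x_p=t$; load $B$; test
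$x_p=t$.
\item Assert $\Or(A,B;C)$: assert the four inequalities $C\le A,B\le C+1$;
release $q$; load $B$; test $x_q=t$; release $p$; load $C$; gate; load $A$; test
$x_p=t$.
\item Assert $\Nand(A,B;C)$: assert the same four inequalities; release $p$; load
$B$; test $x_p=t$; release $q$; load $C+1$; mirror gate; load $A$; test $x_q=t$.
\end{itemize}

\begin{proposition}\label{prop:compile}
If all the legs belonging to the translation of a program are perfect, then the
program has an execution in which the parameters have the values of their
registers. Conversely, every execution is realised by perfect legs, starting
from any state with the correct parameter values, provided that no release has
to change the frame or a register by more than $2M$.
\end{proposition}
\begin{proof}
Suppose the legs are perfect. Between two choices of a variable, one of its
registers cannot decrease and the other cannot increase. They are equal whenever
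the variable is loaded. So they have the same value at all these loads, and we
take this as the value chosen. Loading a term sets the frame to its value.

In the translation of $A\le B$, the register $p$ passes from $A$ to $B$ without
decreasing, so the assertion holds. In that of $\Or(A,B;C)$, the frame is $C$
during the gate. We have $x_q\le B$ at the start of the gate and $x_p\le A$ at its
end, and so $\max(A,B)\ge C+1$ by Lemma~\ref{lem:excess}(iv). In the same way,
Lemma~\ref{lem:excess}(v) gives $\min(A,B)\le C$ for $\Nand$.

Conversely, take an execution. At each release, give the released quantity the
value it must have when it is next tested. Leave everything else constant,
except that for $A\le B$ we raise $x_p$ to $B$ during the last test. Perfect legs
exist by parts (iii)--(v) of Lemma~\ref{lem:excess}.
\end{proof}

To \emph{clear} means to release the frame and every register that is not a
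parameter, so that they can be returned to zero. In the tours constructed below,
the frame never changes by more than $2M$ on a leg. So
Proposition~\ref{prop:tour}(i) applies to them.

\section{Horofunctions and geodesics}
\label{sec:main}

Write $\|\cdot\|$ for the $\ell^1$ norm on $\Z^k$.

\begin{lemma}\label{lem:height}
Let $f$ be a height function with $f(0)=0$, and let $\Omega\subset\Z^k$ be finite
and non-empty. There are height functions $f_0,\dots,f_l$ such that
$f_0=\|\cdot\|$, each $f_i$ is obtained from $f_{i-1}$ by adding $2$ at a single
point $z_i$, and $f_l-f$ is constant on $\Omega$.
\end{lemma}
\begin{proof}
Take an even $T$ with $f+T\ge f_0$ on $\Omega$, and put
\[
h(m):=\max\Big(\|m\|,\ \max_{m'\in\Omega}\big(f(m')+T-\|m-m'\|\big)\Big).
\]
This function is $1$-Lipschitz and has the parity of $f_0$, so it is a height
function. It equals $f+T$ on $\Omega$, and it equals $f_0$ off a finite set. If
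$h\ne f_0$, let $z$ maximise $h$ on the set where $h>f_0$. A higher neighbour of
$z$ would also lie in this set, so all neighbours of $z$ are lower. Subtracting
$2$ at $z$ therefore leaves a height function that is at least $f_0$. Repeat until
$f_0$ is reached.
\end{proof}

\begin{theorem}\label{thm:universal}
Let $k\ge1$ and $n\ge4k+28$. For every height function $f$ on $\Z^k$ with
$f(0)=0$, there is a horofunction $\xi$ of $B_n$ such that
\[
\xi(\sigma_1^{m_1}\sigma_3^{m_2}\cdots\sigma_{2k-1}^{m_k})=f(m)
\qquad\text{for all $m\in\Z^k$.}
\]
If equality is required only on a finite set, then $\xi$ may be taken to be a
Busemann point.
\end{theorem}
\begin{proof}
Since the boundary is compact, it is enough to prove the second statement. Let
$\Omega$ be a finite set containing $0$, and take $f_i$ and $z_i$ from
Lemma~\ref{lem:height}. Let $\Omega'$ be a finite set containing $\Omega$, the
$z_i$, and their neighbours.

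We use parameters $X_1,\dots,X_k,Y_1,\dots,Y_k$ and five variables, so that
$N=4k+26$ by~\eqref{eq:N}. By Lemma~\ref{lem:relation}, there is a program $\Pi_i$
that can be executed exactly when
\[
Y_1=\dots=Y_k\qquad\text{and}\qquad X-Y\in\Omega'\setminus\{z_i\}.
\]
Our sequence of steps is an empty test, then the translations of
$\Pi_1,\dots,\Pi_l$, each followed by an empty test, and finally a clearing. Let
$g$ be the product of its braids, and put
$s^m:=s_{X_1}^{m_1}\cdots s_{X_k}^{m_k}$. We claim that, for $M$ large,
\begin{equation}\label{eq:profile}
L(gs^m)=c_0+f_l(m)\qquad\text{for all $m\in\Omega$.}
\end{equation}

Define the \emph{position} of a state to be $X-Y\in\Z^k$. By
Lemma~\ref{lem:excess}(i), a sequence of legs from position $m'$ to position $m$
has excess at least $\|m-m'\|$, and of the same parity. We show by induction that
a tour having position $m$ at the empty test after $\Pi_i$ has accumulated excess
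at least $f_i(m)$. For $i=0$, meaning the initial empty test, this is clear. For
$i>0$, let $m'$ be the position at the preceding empty test. The accumulated
excess is at least $f_{i-1}(m')+\|m-m'\|$. If $m\ne z_i$, this is at least
$f_{i-1}(m)=f_i(m)$. If $m'\ne z_i$, it equals $f_i(m')+\|m-m'\|\ge f_i(m)$. If
$m=m'=z_i$, then the legs belonging to $\Pi_i$ cannot all be perfect, by
Proposition~\ref{prop:compile}. The excess then grows by at least $2$, and so
reaches $f_i(z_i)$. Together with~\eqref{eq:length} and the Lipschitz property of
$f_l$, this proves the lower bound in~\eqref{eq:profile}.

The bound $f_i(m)$ is attained with $Y=0$ for each $m\in\Omega'$, again by
induction. If $m\ne z_i$, pass through $\Pi_i$ by perfect legs at position $m$. If
$m=z_i$, do so at a neighbour $m'$, and move to $m$ by a single crossing during
the empty test. This costs $f_i(m')+1=f_i(m)$ in all. Only finitely many
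executions are used, and they do not depend on $M$. So one $M$ serves for all of
them and for the final clearing. This proves~\eqref{eq:profile}.

Put the register of $X_i$ in positions $(N-2i+1,N-2i+2)$, and conjugate all the
stations and tours by $\Delta$. This takes stations to stations and turns $s^m$
into $\sigma^m:=\sigma_1^{m_1}\sigma_3^{m_2}\cdots\sigma_{2k-1}^{m_k}$.
Proposition~\ref{prop:tour} now gives $\beta\in B_{N+1}$ with
\[
|\beta\sigma^m|-|\beta|=f_l(m)-f_l(0)=f(m)\qquad\text{for all $m\in\Omega$.}
\]

Since $n\ge N+2$, we may form
$\eta:=\sigma_{N+1}\cdots\sigma_1\sigma_1\cdots\sigma_{N+1}\in B_n$. For
$\gamma\in B_{N+1}$ and $j\ge0$, we have $|\gamma\eta^j|=|\gamma|+2(N+1)j$. Indeed,
strand $N+2$ has linking number $2j$ with each earlier strand, and deleting it
leaves $\gamma$. So the points $\beta^{-1}\eta^j$ lie on a geodesic ray. Its limit
$\xi$ satisfies $\xi(x)=|\beta x|-|\beta|$ for all $x\in B_{N+1}$, and is the
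required Busemann point.
\end{proof}

An \emph{integer-weighted automaton} is a non-deterministic finite automaton in
which each transition carries an integer. It accepts a word if some path of total
weight zero from the initial state to a final state spells that word. Halava and
Harju~\cite{hh} proved that it is undecidable whether such an automaton accepts
every word over its alphabet.

\begin{theorem}\label{thm:undecidable}
Fix $n\ge47$. No algorithm decides, given a finite automaton over the Artin
generators of $B_n$ and their inverses, whether it accepts a geodesic word.
In particular, the language of geodesics of $B_n$ is not regular, not
context-free, and not indexed.
\end{theorem}
\begin{proof}
Let $\mathcal{A}$ be an integer-weighted automaton whose states are positive
integers, with initial state $1$. Adjoin an isolated final state $0$, having a
loop of weight zero for each letter. We use parameters $X,Y$, variables
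$y,z,y',z'$, and five auxiliary variables. So $N=46$. The variable $y$ will record
the total weight, and $z-y$ the current state of the automaton.

Given a word $w$ over the alphabet of $\mathcal{A}$, we use
Lemma~\ref{lem:relation} to form the following program.
\begin{itemize}
\item Opening: choose $y$ and $z$, and assert that $y=Y$ and $z=X+1$.
\item For each letter $a$ of $w$ in turn: choose $y'$ and $z'$; assert that
$(z-y,\,y'-y,\,z'-y)$ equals $(i,\,\delta,\,\delta+j)$ for some transition from $i$
to $j$ with label $a$ and weight $\delta$; choose $y$ and $z$, and assert that
$y=y'$ and $z=z'$.
\item Closing: assert that $y=Y$ and that $z-y$ is a final state.
\end{itemize}
Translate this into steps, insert empty tests before and after the opening, and
clear at the end. Let $g_w$ be the product of the braids, and let $c_w$ be the
constant in~\eqref{eq:length}.

With $X=Y=0$, the program can be executed exactly when $\mathcal{A}$ accepts $w$.
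The instructions for each letter choose every variable afresh and use both $p$ and
$q$, and all the values involved are within a constant of $y$. This constant is
computable from $\mathcal{A}$. Also, $y=0$ at the opening and at the closing. So we
can compute a value of $M$, independent of $w$, for which the proviso of
Proposition~\ref{prop:compile} holds in all the executions considered here. The
total excess of a tour to $g_w$ is even. Hence $L(g_w)=c_w$ if $w$ is accepted, and
$L(g_w)\ge c_w+2$ otherwise.

For every $w$, there is also a \emph{reference tour} to $g_w$ of length $c_w+2$. It
changes $X$ to $-1$ during the first empty test and back to $0$ during the second.
All its other legs are perfect, and follow the execution in which $y=z=0$
throughout. We fix once and for all how the instructions for each letter are
executed in this case. The legs and frames belonging to a letter of $w$ then depend
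only on that letter and its predecessor. Those at the end depend only on the last
letter.

Let $\mathcal{L}$ be the set of words produced by the proof of
Proposition~\ref{prop:tour}(i) from the reference tours, as $w$ ranges over all words
and $\Phi$ over all admissible elements. In such a word, the legs and the powers of
$\partial$ are determined by $w$ in the local way just described. Each $J_j'$ ranges
independently over a regular language, given by~\eqref{eq:positive}, that depends
only on $\cP_j$ and the parity of $t_j$. So $\mathcal{L}$ is a regular language of
words in $B_{47}$, and an automaton for it can be computed from $\mathcal{A}$.

The word of $\mathcal{L}$ corresponding to $w$ and $\Phi$ represents $\Phi g_w$ and has
length $\exp(\Phi)+c_w+2$. If $w$ is accepted, then by
Proposition~\ref{prop:tour}(i) this word is not geodesic, whatever $\Phi$ may be. If
$w$ is not accepted, then by Proposition~\ref{prop:tour}(ii) it is geodesic for some
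$\Phi$. Thus $\mathcal{L}$ contains a geodesic if and only if $\mathcal{A}$ fails to accept
some word. This proves the first statement.

Indexed languages include the context-free ones, are effectively closed under
intersection with regular languages, and have a decidable emptiness
problem~\cite{aho}. The second statement follows.
\end{proof}

\end{document}
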